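\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{A perfect group which is a product of two nilpotent subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the product of two nilpotent subgroups need not be soluble: there is a non-trivial perfect group which is the product of an elementary abelian $2$-group and a group of class two. There are also finite $2$-groups of every derived length with such a factorization, so that the derived length in the Kegel--Wielandt theorem is not bounded by any function of the classes of the factors. As a consequence we obtain a skew brace whose multiplicative group is nilpotent and whose additive group is not soluble.
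\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

The theory of factorized groups rests on two classical results. N.~It\^o proved that a group $G=AB$ which is the product of two abelian subgroups is metabelian \cite{Ito}. H.~Wielandt and O.~Kegel proved that a \emph{finite} group which is the product of two nilpotent subgroups is soluble \cite{Wielandt,Kegel}. The second theorem differs from the first in needing a finiteness assumption, and in giving no bound for the derived length. Two questions have therefore accompanied it since the early 1960s (see the monograph \cite{AFG}). Is every product of two nilpotent subgroups soluble? Is the derived length of a finite product of nilpotent subgroups of classes $\alpha$ and $\beta$ bounded in terms of $\alpha$ and $\beta$? The latter question was recorded by L.~Kazarin as Problem 14.43 in the Kourovka Notebook \cite{Kourovka}.

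In the finite case F.~Gross and E.~Pennington showed that the term $G^{(\alpha+\beta)}$ of the derived series is nilpotent \cite{Gross,Pennington}. The conjecture that this term is always trivial was refuted by J.~Cossey and S.~Stonehewer \cite{CS}. For finite $p$-groups, M.~Morigi and A.~Mann obtained bounds for the derived length which depend on the orders of the derived subgroups of the factors \cite{Morigi,Mann}. To our knowledge both questions have remained open, even when one factor is abelian and the other has class two.

Here we answer both of them in the negative. We consider a group $G(R)$ of orthogonal $3\times 3$ matrices over a commutative ring $R$ of characteristic two, and we show that it is the product of an elementary abelian $2$-group and a group of class at most two (Section \ref{factorization}). Finite rings $R$ give finite $2$-groups of every derived length (Theorem \ref{finite}), and It\^o's case $\alpha=\beta=1$ turns out to be the only one in which a bound exists (Corollary \ref{only Ito}). For a suitable infinite ring the group $G(R)$ is non-trivial and perfect (Theorem \ref{perfect}), so that a product of two nilpotent groups may have no non-trivial soluble quotient at all.

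The closest earlier result concerns Lie algebras. A finite-dimensional Lie algebra which is the sum of two nilpotent subalgebras is soluble when the characteristic is different from two \cite{Goto,Panyukov,Zusmanovich}, whereas A.~Petravchuk found in characteristic two a non-soluble sum of an abelian and a nilpotent subalgebra \cite{Petravchuk}. No exponential map is available to turn such an algebra into a group. Our groups are instead the groups of points of an infinitesimal group scheme whose Lie algebra has this property (Remark \ref{Lie}). The proofs use only matrix computations. The last section also contains an application to skew braces, which answers a question of A.~Smoktunowicz and L.~Vendramin \cite[Problem 19.90(b)]{Kourovka} (Corollary \ref{brace}), and one to Hopf--Galois theory (Corollary \ref{HG}).

\section{Preliminaries}

\subsection{Factorized groups and skew braces}

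We write $[g,h]=g^{-1}h^{-1}gh$. The derived series of a group $G$ is defined by $G^{(0)}=G$ and $G^{(d+1)}=[G^{(d)},G^{(d)}]$. The \emph{derived length} of a soluble group is the least $d$ with $G^{(d)}=1$, and $G$ is \emph{perfect} if $G^{(1)}=G$. A group $G$ is the \emph{product} of two subgroups $A$ and $B$, written $G=AB$, if each of its elements has the form $ab$ with $a\in A$ and $b\in B$. Taking inverses shows that then $G=BA$ as well. The factorization is \emph{exact} if $A\cap B=1$, or equivalently if the expression $ab$ is unique.

A \emph{skew brace} \cite{GV} is a set $G$ with two group operations $\cdot$ and $\circ$ such that
\[
x\circ (y\cdot z)=(x\circ y)\cdot x^{-1}\cdot (x\circ z)
\]
for all $x,y,z\in G$, where $x^{-1}$ is the inverse of $x$ in $(G,\cdot)$. One calls $(G,\cdot)$ the \emph{additive} group and $(G,\circ)$ the \emph{multiplicative} group. The following construction is well known (see \cite{SV}, and \cite{Byott} for its Hopf--Galois form).

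\begin{lemma}\label{exact brace}
Let $G=AB$ be an exact factorization. The formula
\[
(ab)\circ y=ayb \qquad (a\in A,\ b\in B,\ y\in G)
\]
defines a skew brace with additive group $G$ and with multiplicative group isomorphic to $A\times B$.
\end{lemma}

\begin{proof}
We have $(ab)\circ(a'b')=(aa')(b'b)$, so the bijection $ab\mapsto (a,b^{-1})$ carries $\circ$ to the group law of $A\times B$. For $x=ab$ we also have
\[
(x\circ y)\,x^{-1}\,(x\circ z)=(ayb)(b^{-1}a^{-1})(azb)=ayzb=x\circ (yz). \qedhere
\]
\end{proof}

\subsection{Rings of height one}

All rings are commutative and unital.

\begin{definition}
A \emph{ring of height one} is an $\F_2$-algebra of the form $R=\F_2\oplus I$, where $I$ is an ideal such that $x^2=0$ for every $x\in I$.
\end{definition}

The ideal $I$ is the set of nilpotent elements of $R$, and we denote it by $I_R$ when several rings are involved. Every $u\in 1+I$ satisfies $u^2=1$, so $1+I$ is an elementary abelian $2$-group under multiplication. Since squaring is a ring endomorphism in characteristic two, it suffices to check the condition $x^2=0$ on a set of generators of the ideal $I$. This condition does not force products of distinct elements of $I$ to vanish.

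\begin{example}\label{Rn}
For $n\geq 1$ the ring
\[
R_n=\F_2[\varepsilon_1,\dots,\varepsilon_n]/(\varepsilon_1^2,\dots,\varepsilon_n^2)
\]
has height one, with $I=(\varepsilon_1,\dots,\varepsilon_n)$. The square-free monomials form a basis of $R_n$ over $\F_2$. Hence $|I|=2^{2^n-1}$, and $I^m=0$ if and only if $m>n$.
\end{example}

\subsection{The group $G(R)$}

Let $R=\F_2\oplus I$ be a ring of height one. We equip the module $R^3$ of column vectors with its standard basis $e_1,e_2,e_3$ and with the bilinear form
\[
\langle x,y\rangle=x_1y_1+x_2y_2+x_3y_3.
\]
A matrix $g$ is an isometry of this form exactly when $g^{T}g=1$. Congruences between matrices are understood entrywise. We define
\[
G(R)=\{\,g\in \SL_3(R)\mid g^{T}g=1 \text{ and } g\equiv 1 \bmod I\,\}.
\]
This is a group, being the intersection of the isometry group with the kernel of the reduction map $\SL_3(R)\to \SL_3(\F_2)$. Put $v=e_1+e_2+e_3$. The two subgroups of $G(R)$ that we shall study are
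\[
A(R)=\{\,\diag(u_1,u_2,u_3)\mid u_i\in 1+I,\ u_1u_2u_3=1\,\},
\qquad
B(R)=\{\,g\in G(R)\mid gv=v\,\}.
\]
The elements of $A(R)$ are isometries because $u_i^2=1$. The group $A(R)$ is isomorphic to $(1+I)\times(1+I)$, so it is an elementary abelian $2$-group.

An inclusion $R\subseteq R'$ of rings of height one satisfies $I_R=R\cap I_{R'}$, and it gives an inclusion $G(R)\subseteq G(R')$.

\section{The group $G(R)$ is the product of an abelian group and a group of class at most two}
\label{factorization}

In this section $R=\F_2\oplus I$ is any ring of height one.

\subsection{The congruence subgroup of $\SL_2(R)$}

Let
\[
S(R)=\{\,h\in \SL_2(R)\mid h\equiv 1 \bmod I\,\}.
\]

\begin{lemma}\label{SL2}
The map
\[
\varphi\colon S(R)\longrightarrow I\oplus I,\qquad
\begin{pmatrix} a&b\\ c&d\end{pmatrix}\longmapsto (ab,\,cd),
\]
is a surjective homomorphism to the additive group $I\oplus I$. Its kernel consists of the scalar matrices $\diag(u,u)$ with $u\in 1+I$. In particular $S(R)$ is nilpotent of class at most two, and its exponent divides $4$.
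\end{lemma}

\begin{proof}
Take two elements of $S(R)$,
\[
h=\begin{pmatrix} a&b\\ c&d\end{pmatrix},\qquad
h'=\begin{pmatrix} a'&b'\\ c'&d'\end{pmatrix},\qquad\text{so that}\qquad
hh'=\begin{pmatrix} aa'+bc'&ab'+bd'\\ ca'+dc'&cb'+dd'\end{pmatrix}.
\]
We have $a^2=d^2=1$ and $b^2=c^2=0$. As the characteristic is two, we also have $a'd'+b'c'=\det h'=1$. Therefore
\begin{align*}
(aa'+bc')(ab'+bd')&=a^2a'b'+ab\,(a'd'+b'c')+b^2c'd'=ab+a'b',\\
(ca'+dc')(cb'+dd')&=c^2a'b'+cd\,(a'd'+b'c')+d^2c'd'=cd+c'd',
\end{align*}
which says that $\varphi(hh')=\varphi(h)+\varphi(h')$. The upper and the lower unitriangular matrices in $S(R)$ are mapped onto $I\oplus 0$ and $0\oplus I$ respectively, so $\varphi$ is surjective.

Since $a$ and $d$ are units, $\varphi(h)=0$ if and only if $b=c=0$, and in that case $d=a^{-1}=a$. Conversely, $\diag(u,u)$ belongs to the kernel for every $u\in 1+I$. The kernel is thus central, and both the kernel and the image of $\varphi$ are elementary abelian $2$-groups. This gives the last assertion.
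\end{proof}

\subsection{The stabilizer of the vector $v$}

\begin{lemma}\label{stabilizer}
Every isometry of $R^3$ which fixes $v$ has determinant $1$, and the group $B(R)$ is isomorphic to $S(R)$.
\end{lemma}

\begin{proof}
Put $w_1=e_1+e_3$ and $w_2=e_2+e_3$. The vectors $v,w_1,w_2$ form a basis of $\F_2^3$, hence of $R^3$, and
\[
\langle v,v\rangle=1,\qquad \langle v,w_i\rangle=0,\qquad \langle w_i,w_i\rangle=0,\qquad \lang w_1,w_2\rangle=1 \qquad (i=1,2).
\]
It follows that $W=Rw_1\oplus Rw_2$ is the orthogonal complement of $v$, and that on $W$ the form is the determinant:
\[
\langle x_1w_1+x_2w_2,\ y_1w_1+y_2w_2\rangle=x_1y_2+x_2y_1=\det\begin{pmatrix}x_1&y_1\\ x_2&y_2\end{pmatrix}.
\]
An isometry which fixes $v$ preserves $W$, and an endomorphism of $W$ preserves the form if and only if its determinant is $1$. In the basis $v,w_1,w_2$ the isometries which fix $v$ are therefore exactly the block matrices
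\[
\begin{pmatrix}1&0\\ 0&h\end{pmatrix},\qquad h\in \SL_2(R).
\]
They all have determinant $1$. Being congruent to the identity modulo $I$ does not depend on the basis, so such an isometry lies in $B(R)$ if and only if $h\in S(R)$.
\end{proof}

\subsection{The factorization}

\begin{theorem}\label{product}
For every ring $R$ of height one, $G(R)=A(R)B(R)$ is an exact factorization. The factor $A(R)$ is an elementary abelian $2$-group, and the factor $B(R)$ is nilpotent of class at most two and of exponent dividing $4$. If $R$ is finite, then $G(R)$ is a finite $2$-group of order $|I|^5$.
\end{theorem}

\begin{proof}
Let $g\in G(R)$, and write $gv=u_1e_1+u_2e_2+u_3e_3$. Since $g\equiv 1\bmod I$, each $u_i$ lies in $1+I$. The matrix $a=\diag(u_1,u_2,u_3)$ is then an isometry, it is congruent to $1$ modulo $I$, and $av=gv$. Consequently $b=a^{-1}g$ is an isometry which is congruent to $1$ modulo $I$ and fixes $v$. Lemma \ref{stabilizer} gives $\det b=1$, whence also $\det a=1$. Thus $g=ab$ with $a\in A(R)$ and $b\in B(R)$. The only diagonal matrix which fixes $v$ is the identity, so the factorization is exact.

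The structure of $A(R)$ was noted in the Preliminaries, and that of $B(R)$ follows from Lemmas \ref{SL2} and \ref{stabilizer}. When $R$ is finite we have $|A(R)|=|I|^2$, and the same lemmas give $|B(R)|=|I|^3$.
\end{proof}

\begin{remark}\label{Lie}
The following description is not needed in the proofs. The assignment $R\mapsto G(R)$ is given by an infinitesimal group scheme of height one over $\F_2$ (see \cite[II, \S 7]{DG}). In other words, $G(R)$ is the group of group-like elements of the cocommutative Hopf $R$-algebra $u(\mathfrak g)\otimes R$, where $u(\mathfrak g)$ is the restricted enveloping algebra of a restricted Lie algebra $\mathfrak g$. Here $\mathfrak g$ consists of the symmetric $3\times 3$ matrices of trace zero. It is the direct sum of the subalgebra of diagonal matrices and the subalgebra of matrices with zero row sums. The latter is isomorphic to $\mathfrak{sl}_2$, which is nilpotent in characteristic two. On the other hand, the matrices in $\mathfrak g$ with zero diagonal form a simple Lie algebra of dimension three. The existence of such decompositions of Lie algebras is due to Petravchuk \cite{Petravchuk}. Recovering a Lie bracket from a group commutator by means of two parameters of square zero, as we do in Lemma \ref{relations}(ii), is also classical \cite[II, \S 4]{DG}.
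\end{remark}

\section{The derived length of a finite product is not bounded by the classes of the factors}
\label{length}

Let $R=\F_2\oplus I$ be a ring of height one, and denote the $3\times 3$ matrix units by $E_{ij}$. For $i\neq j$ and $x\in I$ we put
\[
t_{ij}(x)=1+x\,(E_{ij}+E_{ji}),\qquad d_{ij}(x)=1+x\,(E_{ii}+E_{jj}).
\]
Observe that $d_{ij}(x)\in A(R)$.

\begin{lemma}\label{relations}
Let $\{i,j,k\}=\{1,2,3\}$ and $x,y\in I$. Then:
\begin{enumerate}[(i)]
\item $t_{ij}(x)\in G(R)$ and $t_{ij}(x)^2=1$;
\item $[t_{ij}(x),t_{jk}(y)]=t_{ik}(xy)$;
\item $t_{ij}(x)\,t_{ij}(y)\,t_{ij}(x+y)=d_{ij}(xy)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $s=E_{ij}+E_{ji}$ and $s'=E_{jk}+E_{kj}$, so that
\[
s^2=E_{ii}+E_{jj},\qquad ss'=E_{ik},\qquad s's=E_{ki}.
\]

(i) The matrix $1+xs$ is symmetric, its square is $1+x^2s^2=1$, and its determinant is $1-x^2=1$.

(ii) By (i), the commutator is the square of $(1+xs)(1+ys')=1+N$, where $N=xs+ys'+xy\,ss'$. This square is $1+N^2$. In the expansion of $N^2$ all the terms divisible by $x^2$ or by $y^2$ vanish, and what remains is
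\[
N^2=xy\,(ss'+s's)=xy\,(E_{ik}+E_{ki}).
\]

(iii) We have $t_{ij}(x)t_{ij}(y)=t_{ij}(x+y)+xy\,s^2$. Multiplying on the right by $t_{ij}(x+y)$ and using (i), we obtain
\[
1+xy\,s^2+xy(x+y)\,s^3=1+xy\,s^2. \qedhere
\]
\end{proof}

\begin{lemma}\label{derived}
For every $d\geq 0$ one has $G(R)^{(d)}=1$ if and only if $I^{2^d}=0$.
\end{lemma}

\begin{proof}
Suppose that $g,h\in G(R)$ are both congruent to $1$ modulo $I^m$. The identity
\[
[g,h]-1=g^{-1}h^{-1}\big((g-1)(h-1)-(h-1)(g-1)\big)
\]
shows that $[g,h]\equiv 1\bmod I^{2m}$. By induction, all the elements of $G(R)^{(d)}$ are congruent to $1$ modulo $I^{2^d}$. Hence $I^{2^d}=0$ implies $G(R)^{(d)}=1$.

For the converse, we claim that
\[
t_{ik}(x_1x_2\cdots x_{2^d})\in G(R)^{(d)}\qquad\text{for all } i\neq k \text{ and all } x_1,\dots,x_{2^d}\in I.
\]
For $d=0$ this is Lemma \ref{relations}(i). Assume that the claim holds for $d$. A product of $2^{d+1}$ elements of $I$ has the form $xy$, where $x$ and $y$ are products of $2^d$ elements of $I$. Let $j$ be the index different from $i$ and $k$. Then $t_{ij}(x)$ and $t_{jk}(y)$ lie in $G(R)^{(d)}$, and Lemma \ref{relations}(ii) shows that $t_{ik}(xy)$ lies in $G(R)^{(d+1)}$. This proves the claim. If $G(R)^{(d)}=1$, it follows that every product of $2^d$ elements of $I$ is zero.
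\end{proof}

\begin{theorem}\label{finite}
For every $d\geq 1$ there is a finite $2$-group of derived length $d$ with an exact factorization $AB$, where $A$ is elementary abelian and $B$ has class at most two and exponent dividing $4$. More precisely, $G(R_n)$ has order $2^{5(2^n-1)}$ and derived length $\lfloor \log_2 n\rfloor+1$.
\end{theorem}

\begin{proof}
The factorization and the order of $G(R_n)$ are given by Theorem \ref{product} and Example \ref{Rn}. By Lemma \ref{derived} and Example \ref{Rn}, the derived length of $G(R_n)$ is the least $d$ such that $2^d>n$. For the first assertion take $n=2^{d-1}$.
\end{proof}

\begin{corollary}\label{only Ito}
Let $\alpha,\beta\geq 1$. The finite groups which are products of two nilpotent subgroups of classes $\alpha$ and $\beta$ have bounded derived length if and only if $\alpha=\beta=1$.
\end{corollary}

\begin{proof}
If $\alpha=\beta=1$, these groups are metabelian by It\^o's theorem \cite{Ito}. Otherwise we may assume that $\beta\geq 2$. Choose finite $2$-groups $P$ and $Q$ of classes $\alpha$ and $\beta$, for instance cyclic or dihedral ones. The group $G(R_n)\times P\times Q$ is the product of the subgroups $A(R_n)\times P\times 1$ and $B(R_n)\times 1\times Q$, whose classes are $\alpha$ and $\beta$. By Theorem \ref{finite} its derived length tends to infinity with $n$.
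\end{proof}

\section{A product of two nilpotent groups can be perfect}
\label{infinite}

By Theorem \ref{product} and Lemma \ref{derived}, the group $G(R)$ is a non-soluble product of two nilpotent subgroups as soon as the ideal $I$ is not nilpotent. This is the case, for example, for $R=\bigcup_n R_n$. To obtain a perfect group we need generators for $G(R)$, and a ring in which every element of $I$ can be factorized.

\begin{lemma}\label{generators}
Let $R=\F_2\oplus I$ be a ring of height one. Every $g\in G(R)$ can be written as
\[
g=t_{12}(x)\,t_{13}(y)\,t_{23}(z)\,d_{13}(p)\,d_{23}(q)\qquad\text{with } x,y,z,p,q\in I.
\]
\end{lemma}

\begin{proof}
The diagonal entries of an element of $G(R)$ are units, its other entries lie in $I$, and its columns are pairwise orthogonal. Left multiplication by $t_{ij}(x)$ adds $x$ times row $i$ to row $j$ and, simultaneously, $x$ times row $j$ to row $i$. It does not change the remaining row.

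Put $x=g_{21}g_{11}^{-1}$ and $g'=t_{12}(x)g$, so that $g'_{21}=0$. Next put $y=g'_{31}(g'_{11})^{-1}$ and $g''=t_{13}(y)g'$, so that $g''_{21}=g''_{31}=0$. The first column of $g''$ is a unit multiple of $e_1$, and by orthogonality $g''_{12}=g''_{13}=0$.

Finally put $z=g''_{32}(g''_{22})^{-1}$ and $a=t_{23}(z)g''$. The matrix $a$ has the same first row and first column as $g''$, and $a_{32}=0$. Its second column is thus a unit multiple of $e_2$, and by orthogonality $a_{23}=0$. Hence $a=\diag(u_1,u_2,u_3)$ with $u_i\in 1+I$, and $\det a=1$ gives $u_3=u_1u_2$. This means that $a=d_{13}(p)\,d_{23}(q)$ with $p=u_1-1$ and $q=u_2-1$. By Lemma \ref{relations}(i) we have $g=t_{12}(x)\,t_{13}(y)\,t_{23}(z)\,a$.
\end{proof}

\begin{lemma}\label{extension}
Let $R$ be a finite ring of height one, and let $z\in I_R$. There is a finite ring $R'\supseteq R$ of height one in which $z=xy$ for some $x,y\in I_{R'}$.
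\end{lemma}

\begin{proof}
The ring $T=R[X,Y]/(X^2,Y^2)$ is a free $R$-module with basis $1,X,Y,XY$. Let $R'=T/(XY+z)$, and let $x$ and $y$ be the images of $X$ and $Y$ in $R'$. The ring $R'$ is finite, and $xy=z$ holds in it.

We check that the natural map $R\to R'$ is injective. An element of the ideal $(XY+z)$ of $T$ has the form
\[
(a+bX+cY+dXY)(XY+z)=az+bz\,X+cz\,Y+(a+dz)\,XY
\]
with $a,b,c,d\in R$. If this element lies in $R$, then $a=dz$, and the element is equal to $az=dz^2=0$.

The homomorphism $T\to\F_2$ which sends $I_R$, $X$ and $Y$ to zero vanishes on $XY+z$. Therefore $R'=\F_2\oplus I'$, where $I'$ is the ideal generated by $I_R$, $x$ and $y$. All these generators have square zero, so $R'$ has height one.
\end{proof}

We now define a chain
\[
\Omega_0\subseteq \Omega_1\subseteq \Omega_2\subseteq\cdots
\]
of finite rings of height one. We start with $\Omega_0=R_1=\F_2[\varepsilon_1]/(\varepsilon_1^2)$. The ring $\Omega_{m+1}$ is obtained from $\Omega_m$ by applying Lemma \ref{extension} finitely many times, once for each element of $I_{\Omega_m}$. The union $\Omega=\bigcup_m\Omega_m$ is a countable ring of height one, and every element of $I_\Omega$ is a product of two elements of $I_\Omega$.

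Let $z\in I_\Omega$, and write $z=xy$ with $x,y\in I_\Omega$. For $\{i,j,k\}=\{1,2,3\}$, Lemma \ref{relations}(ii) shows that $t_{ik}(z)=[t_{ij}(x),t_{jk}(y)]$. Thus all the matrices $t_{ik}(z)$ with $z\in I_\Omega$ are commutators in $G(\Omega)$. By Lemma \ref{relations}(iii), the matrix $d_{ij}(z)=t_{ij}(x)\,t_{ij}(y)\,t_{ij}(x+y)$ is then a product of three commutators. It follows from Lemma \ref{generators} that every element of $G(\Omega)$ is a product of nine commutators.

The group $G(\Omega)$ is not trivial, since it contains $t_{12}(\varepsilon_1)$. It is the union of the finite $2$-groups $G(\Omega_m)$, and it has the factorization of Theorem \ref{product}. We have proved our main result.

\begin{theorem}\label{perfect}
There is a non-trivial perfect group $G$ with an exact factorization $G=AB$, where $A$ is an elementary abelian $2$-group and $B$ is nilpotent of class at most two and of exponent dividing $4$. The group $G$ can be chosen to be a countable locally finite $2$-group in which every element is a product of nine commutators. In particular, the product of two nilpotent subgroups need not be soluble.
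\end{theorem}

By It\^o's theorem the class of $B$ is exactly two, and no smaller pair of classes is possible.

A skew brace with nilpotent multiplicative group is known to have a soluble additive group when it is finite \cite{TQ}. This does not extend to infinite skew braces.

\begin{corollary}\label{brace}
There is a skew brace whose multiplicative group is nilpotent of class two and whose additive group is non-trivial and perfect. For every $d\geq 1$ there is a finite skew brace whose multiplicative group has class at most two and whose additive group has derived length $d$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{exact brace} to the groups of Theorems \ref{perfect} and \ref{finite}.
\end{proof}

Let $L/K$ be a finite Galois extension with group $\Gamma$. By the theorem of C.~Greither and B.~Pareigis \cite{GP}, the Hopf--Galois structures on $L/K$ correspond bijectively to the regular groups of permutations of the set $\Gamma$ which are normalized by the left translations. The isomorphism class of such a group is called the \emph{type} of the structure.

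\begin{corollary}\label{HG}
For every $d\geq 1$ there is a finite $2$-group $\Gamma$ of class at most two such that every Galois extension with group $\Gamma$ admits a Hopf--Galois structure whose type has derived length $d$.
\end{corollary}

\begin{proof}
Let $G=AB$ be as in Theorem \ref{finite}, and let $\Gamma=(G,\circ)\cong A\times B$ be as in Lemma \ref{exact brace}. The permutations $\lambda_g\colon y\mapsto gy$, for $g\in G$, form a regular group of permutations of $\Gamma$ which is isomorphic to $G$. The left translation of $\Gamma$ by the element $ab$ is $y\mapsto ayb$, and it conjugates $\lambda_g$ to $\lambda_{aga^{-1}}$.
\end{proof}

\begin{remark}
Characteristic two is used throughout Section \ref{factorization}, and all our groups are locally finite. We therefore leave open whether the derived length is bounded in terms of the classes of the factors for finite groups of odd order, and whether a finitely generated product of two nilpotent subgroups must be soluble.
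\end{remark}

\end{document}
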